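\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathcal H}
\newcommand{\bx}{\mathbf x}
\newcommand{\bo}{\mathbf o}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\FillVol}{FillVol}

\numberwithin{equation}{section}

\begin{document}

\title[Filling volume of spheres]{Filling volume of spheres and minimality of spherical caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
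M.~Gromov conjectured that the round hemisphere has the least volume among the fillings of its boundary sphere. We prove this conjecture up to a factor of~$2$ in every dimension. We also prove the sharp inequality, with its equality case, for every domain of the $n$-dimensional hemisphere lying at height at least~$6/\sqrt n$ above the equator. In particular, a spherical cap of any given radius less than~$\pi/2$ is the unique minimal filling of its boundary once the dimension is large. Finally, every surface filling the circle of length~$2\pi$ has area greater than~$5.52$. The proofs use a barycenter construction in Minkowski space.
\end{abstract}

\maketitle

\tableofcontents

\section{Fillings and systoles}

We show that the boundary distance functions of a filling of the round sphere can be viewed as cones in Minkowski space, and that such a cone has a canonical center. In positive curvature, this center plays the role that the barycenter plays in the minimal entropy theorem.

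We first recall the problem and what is known about it. Our results are stated in Section~\ref{results}.

Let $n\geq 2$. Write the points of the unit sphere $S^n\subset\R^n\times\R$ as $x=(\bar x,z)$, and let $d$ be the spherical distance. Let $S^n_+=\{z>0\}$ be the open hemisphere and $S^{n-1}$ its equator. By a \emph{domain} we mean a compact connected $n$-dimensional submanifold~$\Omega$ of the closed hemisphere, with smooth boundary.

A \emph{filling} of~$\partial\Omega$ is a compact connected Riemannian $n$-manifold~$M$, together with a homeomorphism $\iota:\partial M\to\partial\Omega$ such that
\begin{equation}\label{eq:filling}
d(\iota(a),\iota(b))\leq d_M(a,b)\qquad\text{for all } a,b\in\partial M .
\end{equation}
The topology of~$M$ is arbitrary, and $M$ need not be orientable. The domain is a \emph{minimal filling} if $\vol(M)\geq\vol(\Omega)$ for every such~$M$. Denote by $\FillVol(S^{n-1})$ the infimum of the volumes of the fillings of the equator. The filling volume conjecture of M.~Gromov~\cite{Gr} asserts that
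\begin{equation}\label{eq:conj}
\FillVol(S^{n-1})=\vol(S^n_+).
\end{equation}

This is a sharp systolic inequality. Indeed, identify the antipodal points of a round boundary~$\partial M$. Then~\eqref{eq:filling} says that the loops crossing the seam an odd number of times have length at least~$\pi$, while~\eqref{eq:conj} says that the round projective space is optimal under this constraint.

For $n=2$, the conjecture holds for disks by P.~Pu's theorem~\cite{Pu}, and in genus one by the work of V.~Bangert, C.~Croke, S.~Ivanov and M.~Katz~\cite{BCIK}. R.~Z\"ust~\cite{Zu} constructed a form which almost calibrates the hemisphere. For arbitrary topology, L.~Chen, X.~Li and Y.~Zhong~\cite{CLZ} obtained the lower bound $14\zeta(3)/\pi\approx5.357$, and about~$5.40$ in the orientable case.

In higher dimensions, the sharp results have come from nonpositive curvature. Euclidean domains are minimal fillings~\cite{Gr}. So are domains in negatively curved symmetric spaces, by the minimal entropy theorem of G.~Besson, G.~Courtois and S.~Gallot~\cite{BCG}. That theorem extends the inequality of A.~Katok through which M.~Katz and S.~Sabourau~\cite{KS} estimated the systolic ratio of surfaces of large genus. D.~Burago and S.~Ivanov~\cite{BI1,BI2} treated metrics close to a flat or a hyperbolic one, which covers sufficiently small spherical caps. They conjecture that every simple manifold, and in particular every cap of radius less than~$\pi/2$, is a minimal filling; see the survey~\cite{Iv}.

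Since chords are shorter than arcs, the Euclidean result bounds $\FillVol(S^{n-1})$ from below by the volume of the unit ball, which is asymptotic to
\begin{equation}\label{eq:flat}
\sqrt{\frac{2}{\pi n}}\;\vol(S^n_+).
\end{equation}
We know of no earlier bound of a better order.

In Section~\ref{basic}, we construct the center and estimate its Jacobian. In Section~\ref{sphere}, we deduce the bound for the filling volume. Section~\ref{caps} contains the sharp inequality, and Section~\ref{circle} deals with surfaces.

\section{Statement of the results}\label{results}

Our first theorem determines the filling volume of the sphere up to a factor independent of the dimension; compare with~\eqref{eq:flat}.

\begin{theorem}\label{A}
For every $n\geq2$, we have
\[
\tfrac12\vol(S^n_+)<\FillVol(S^{n-1})\leq\vol(S^n_+).
\]
\end{theorem}

The second theorem is sharp. It applies to the whole hemisphere except for a layer of width about~$6/\sqrt n$ along the equator.

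\begin{theorem}\label{B}
Let $\Omega$ be a domain contained in $\{z\geq 6/\sqrt n\}$. Then every filling~$M$ of~$\partial\Omega$ satisfies
\[
\vol(M)\geq\vol(\Omega),
\]
with equality only if $M$ is isometric to~$\Omega$.
\end{theorem}

Thus the conjecture of Burago and Ivanov holds for the cap of radius $R<\pi/2$ in every dimension $n\geq36/\cos^2R$.

For surfaces, the same construction improves the bounds of~\cite{CLZ}.

\begin{theorem}\label{C}
Every filling of the circle of length~$2\pi$, orientable or not, has area greater than~$5.52$.
\end{theorem}

We do not prove the equality~\eqref{eq:conj} in any dimension. Remark~\ref{rem:layer} explains why the scale $1/\sqrt n$ reached in Theorem~\ref{B} is the critical one.

Several ideas are borrowed. Mapping a filling to a function space by boundary distances goes back to~\cite{Gr}. The plan of retracting that space onto the model, and then compressing the retraction to absorb a quadratic error, is due to Burago and Ivanov~\cite{BI1,BI2}. Defining a retraction by the vanishing of a first moment follows~\cite{DE,BCG}. The new ingredient is the Lorentz symmetry of the function space. It gives an estimate that is uniform in the function, in the point of the hemisphere, and in the dimension.

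\section{The Jacobian estimate}\label{basic}

Let $\HH$ be the set of odd $1$-Lipschitz functions $f:S^{n-1}\to(-\frac\pi2,\frac\pi2)$, with the uniform distance. A point $x\in S^n_+$ defines an element $h_x\in\HH$ by
\[
h_x(\alpha)=\tfrac\pi2-d(x,\alpha)=\arcsin\la\bar x,\alpha\ra .
\]
Extending the geodesic from~$x$ to~$x'$ until it meets the equator, we see that $\|h_x-h_{x'}\|_\infty=d(x,x')$.

\begin{proposition}\label{prop:main}
There are locally Lipschitz maps
\[
\cen:\HH\to S^n_+,\qquad \delta:\HH\to[0,\tfrac13]
\]
with the following properties.
\begin{enumerate}
\item We have $\cen(h_x)=x$. Moreover, $\delta(f)=0$ if and only if $f=h_{\cen(f)}$.
\item If $y\mapsto f_y$ is a $1$-Lipschitz map from a Riemannian $n$-manifold to~$\HH$, then $F(y)=\cen(f_y)$ satisfies, almost everywhere,
\[
|\Jac F(y)|\leq e^{2.03\,\delta(f_y)} .
\]
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. Integrals without a specified domain are taken over a unit sphere of dimension $n-1$, with respect to the uniform probability measure. The variable point is denoted by~$e$, and $\nabla$ is the spherical gradient. We write $a\otimes b$ for the linear map $v\mapsto\la b,v\ra a$. For a Lipschitz function~$k$, integration by parts gives
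\begin{equation}\label{eq:parts}
\int\nabla k=(n-1)\int k\,e,\qquad
\int e\otimes\nabla k=\int k\,(n\,e\otimes e-I).
\end{equation}
If $a$ and $u$ take values in $n$-dimensional Euclidean spaces and $|u|\leq1$, then the singular values of $\int a\otimes u$ have sum at most $\int|a|$. Hence
\begin{equation}\label{eq:amgm}
\Big|\det\Big(n\int a\otimes u\Big)\Big|\leq\Big(\int|a|\Big)^n .
\end{equation}

\subsection*{Change of observer}
Equip $\R\times\R^n$ with the Lorentz form $-t^2+|\xi|^2$, and let $\bo=(1,0)$. To $x=(\bar x,z)\in S^n_+$ we associate the unit timelike vector $\bx=(1,\bar x)/z$. Since $|d\bx|^2=|dx|^2/z^2$, the map $\dot x\mapsto z\dot\bx$ identifies $T_xS^n$ isometrically with the Euclidean space~$\bx^\perp$. We use this identification throughout. Define $E\in\bx^\perp$ by
\begin{equation}\label{eq:E}
\bo=(\bx-E)/z .
\end{equation}
Then $|E|^2=1-z^2$. Differentiating $\la\bx,\bo\ra=-1/z$ shows that $-E$ is the gradient of the height~$z$ on~$S^n$.

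To $f\in\HH$ we associate the graph~$\Sigma_f$ of the function
\[
\xi\longmapsto|\xi|\sin f(\xi/|\xi|),\qquad\xi\in\R^n .
\]
Its gradient has squared norm $\sin^2f+\cos^2f\,|\nabla f|^2$, so this function is $1$-Lipschitz precisely because $f$ is. Thus $\Sigma_f$ is a symmetric cone, its nonzero vectors are spacelike, and no two of its points differ by a timelike vector. Note that $\Sigma_{h_x}=\bx^\perp$.

These three properties are Lorentz invariant, and every timelike line meets~$\Sigma_f$ exactly once. Therefore, for every~$x$, the cone~$\Sigma_f$ is a graph of the same kind over~$\bx^\perp$. That is,
\[
\Sigma_f=\{\sigma(\xi)\,\bx+\xi\mid\xi\in\bx^\perp\},\qquad
\sigma(\xi)=|\xi|\sin\varphi(\xi/|\xi|),
\]
where $\varphi$ is an odd $1$-Lipschitz function on the unit sphere of~$\bx^\perp$, with $|\varphi|<\frac\pi2$. We call $\varphi$ \emph{the function~$f$ seen from~$x$}. It vanishes identically if and only if $f=h_x$.

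The unit vectors of~$\Sigma_f$ have two descriptions,
\begin{equation}\label{eq:two}
\tan f(\alpha)\,\bo+\sec f(\alpha)\,\alpha
=\tan\varphi(e)\,\bx+\sec\varphi(e)\,e ,
\end{equation}
and this defines a bi-Lipschitz correspondence $\alpha=\alpha(e)$. Put
\begin{equation}\label{eq:pqw}
\begin{gathered}
p=\sin\varphi\;e+\cos\varphi\,\nabla\varphi,\qquad
q=\cos\varphi\;e-\sin\varphi\,\nabla\varphi,\\
w=1+\la E,p\ra .
\end{gathered}
\end{equation}
The vector~$p$ is the Euclidean gradient of~$\sigma$, so $|p|\leq1$ and $0<w<2$. Finally, set
\[
V(x,f)=\int\varphi\,e\;\in\bx^\perp,\qquad D(x,f)=\int\varphi^2 .
\]

\begin{lemma}\label{lem:var}
The maps $V$ and $D$ extend smoothly to all pairs $(x,f)$ with $f$ continuous and $\|f\|_\infty<\frac\pi2$. For $f\in\HH$, their derivatives in the direction $(\dot x,\dot f)$ are
\[
\dot V=\int\dot\varphi\,e,\qquad \dot D=2\int\varphi\,\dot\varphi,
\]
where $\dot V$ denotes the covariant derivative on the hyperboloid, and
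\begin{equation}\label{eq:var}
\dot\varphi(e)=\frac1z\Big(w(e)\,\dot f(\alpha(e))-\la q(e),\dot x\ra\Big).
\end{equation}
\end{lemma}

\begin{proof}
Each observer~$x$ gives coordinates $(s,e)\mapsto\tan s\,\bx+\sec s\,e$ on de~Sitter space, the set of unit spacelike vectors. In any of these coordinate systems the invariant volume is $\sec^ns\,ds\,de$.

Both $D$ and the components of~$V$ have the form $\int k(\varphi(e),e)$, with $k$ smooth and $k(0,e)=0$. This is the integral of $\cos^ns\;\partial_sk$ over the signed region between $\Sigma_{h_x}$ and~$\Sigma_f$. In the coordinates attached to~$\bo$, it becomes
\[
\int\Big(\int_{h_x(\alpha)}^{f(\alpha)}\tilde k(x,s,\alpha)\sec^ns\,ds\Big)d\alpha ,
\]
where $\tilde k$ is smooth. This formula gives the smooth extension. It also shows that the derivative with respect to~$f$ is
\begin{equation}\label{eq:df}
\int\cos^n\varphi\;\partial_sk(\varphi,e)\;\dot f(\alpha)\sec^nf\;d\alpha .
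\end{equation}

Now consider the bi-Lipschitz map $\bx^\perp\to\bo^\perp$ which lifts a point to~$\Sigma_f$ and then projects it along~$\bo$. The tangent hyperplane of~$\Sigma_f$ has Lorentz normal $\bx+p$, so the Jacobian of this map is $-\la\bx+p,\bo\ra=w/z$. Apply the area formula to unions of segments joining the origin to the points~\eqref{eq:two}. We obtain
\[
\sec^nf\;d\alpha=\frac wz\,\sec^n\varphi\;de .
\]
Substituting in~\eqref{eq:df} gives the first term of~\eqref{eq:var}.

Next fix~$f$, and move the observer by a boost with velocity $v=\dot\bx=\dot x/z$. The coordinates $(t,\xi)$ of a fixed vector $t\bx+\xi$ vary at the rates $-\la v,\xi\ra$ and $-tv$. If $\varphi$ is smooth, it follows that $\dot\sigma=-\la v,\xi\ra+\sigma\la v,p\ra$. On the unit sphere this reads
\[
\cos\varphi\;\dot\varphi=-\la v,\,e-\sin\varphi\;p\ra=-\cos\varphi\,\la v,q\ra ,
\]
which is the second term of~\eqref{eq:var}. In general, approximate~$\varphi$ by its convolutions over the rotation group. They are smooth, odd and $1$-Lipschitz, they converge uniformly, and their gradients converge in~$L^1$. The corresponding functions~$f$ also converge uniformly, so the formulas pass to the limit.
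\end{proof}

\subsection*{The center}
By Lemma~\ref{lem:var}, the derivative of~$V$ with respect to~$x$ is $-L/(nz)$, where
\[
L=n\int e\otimes q .
\]
Put $Q=1-\cos\varphi$ and $\bar Q=\int Q$. Since $q=e-Qe-\nabla Q$, formula~\eqref{eq:parts} gives
\begin{equation}\label{eq:L}
L=(1-\bar Q)I-T,\qquad T=(n+1)\int Q\,(n\,e\otimes e-I).
\end{equation}
The operator~$T$ is symmetric and traceless. We denote its Hilbert--Schmidt norm by~$|T|$.

\begin{lemma}\label{lem:est}
Suppose that $V(x,f)=0$, and let $\delta=(n+1)D(x,f)$. Then $\delta\leq\frac13$, the operator~$L$ is positive definite, and
\[
|T|^2\leq\delta,\qquad
\det L\geq e^{-1.36\,\delta},\qquad
\Big|\int p\,\Big|\leq\frac{2\delta}{3n} .
\]
\end{lemma}

\begin{proof}
The function~$\varphi$ is odd and orthogonal to the linear functions. Hence it involves only spherical harmonics of degree at least~$3$, whose eigenvalues are at least $3(n+1)$. Since $|\nabla\varphi|\leq1$, we get $\delta\leq\frac13$. In particular,
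\begin{equation}\label{eq:Qbar}
\bar Q\leq\frac D2=\frac{\delta}{2(n+1)}\leq\frac1{6(n+1)} .
\end{equation}

The function $Y=\la Te,e\ra$ is a spherical harmonic with eigenvalue~$2n$, and $\int Y^2=\frac{2|T|^2}{n(n+2)}$. Using $|\nabla Q|\leq|\varphi|$, we find
\[
|T|^2=n(n+1)\int QY=\frac{n+1}2\int\la\nabla Q,\nabla Y\ra
\leq\frac{(n+1)\sqrt D}{\sqrt{n+2}}\,|T| .
\]
By~\eqref{eq:Qbar}, it follows that
\[
|T|^2\leq\frac{n+1}{n+2}\,\delta\leq(1-\bar Q)^2\,\delta .
\]
Thus the eigenvalues~$t_i$ of $T/(1-\bar Q)$ satisfy $\sum t_i=0$ and $\sum t_i^2\leq\delta\leq\frac13$. In particular, $L$ is positive definite.

The function $(-\log(1-t)-t)/t^2$ is increasing, and is less than~$0.86$ at $t=1/\sqrt3$. Moreover, $-n\log(1-\bar Q)\leq(n+1)\bar Q\leq\delta/2$. Therefore
\[
-\log\det L=-n\log(1-\bar Q)-\sum\log(1-t_i)\leq0.5\,\delta+0.86\,\delta .
\]

Finally, by~\eqref{eq:parts} and the hypothesis $V=0$,
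\begin{equation}\label{eq:pbar}
\int p=n\int\sin\varphi\;e=n\int(\sin\varphi-\varphi)\,e=-\frac n{n-1}\int Q\,\nabla\varphi .
\end{equation}
Hence $n\,|\int p\,|\leq\frac{n^2}{n^2-1}\cdot\frac\delta2\leq\frac23\delta$.
\end{proof}

\begin{lemma}\label{lem:center}
For every $f\in\HH$, the vector field $V(\cdot,f)$ has exactly one zero in~$S^n_+$.
\end{lemma}

\begin{proof}
Pairing~\eqref{eq:two} with~$\bo$ and using~\eqref{eq:E}, we obtain
\[
\sin\varphi(e)+\la E,e\ra=z\cos\varphi(e)\tan f(\alpha).
\]
Thus $\varphi+\arcsin\la E,\cdot\ra$ tends uniformly to zero as $z\to0$. It follows that $\la V,E\ra<0$ for small~$z$. In other words, $-V$ points outward along the boundary of every sufficiently large cap $\{z\geq z_0\}$. By Lemma~\ref{lem:est}, every zero of~$-V$ is nondegenerate and has index~$+1$. The Poincar\'e--Hopf theorem gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
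Let $\cen(f)$ be the zero given by Lemma~\ref{lem:center}, and let $\delta(f)=(n+1)D(\cen(f),f)$. Both maps are locally Lipschitz, by the implicit function theorem and the uniqueness of the zero. Property~(1) is immediate.

By the theorems of Rademacher and Fubini, at almost every~$y$ the map~$F$ is differentiable, and so is the function $y\mapsto f_y(\alpha)$ for almost every~$\alpha$. Fix such a point, and view $f_y$ from $x=F(y)$. Let $u(e)$ be the gradient at~$y$ of the function corresponding to $\alpha=\alpha(e)$, so that $|u|\leq1$. By dominated convergence, Lemma~\ref{lem:var} applies with $\dot f$ given by these gradients. Differentiating $V(F(y),f_y)=0$, we find
\begin{equation}\label{eq:dF}
dF=L^{-1}\,n\int w\,e\otimes u .
\end{equation}
By~\eqref{eq:amgm} and Lemma~\ref{lem:est},
\begin{equation}\label{eq:Jac}
|\Jac F|\leq\frac{\big(1+|\int p\,|\big)^n}{\det L}\leq e^{(2/3+1.36)\,\delta}\leq e^{2.03\,\delta}.
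\end{equation}
This proves~(2).
\end{proof}

\section{Filling volume of the sphere in every dimension}\label{sphere}

Let $\Omega\subset S^n_+$ be a domain, contained in the cap $\Omega_R=\{z\geq\cos R\}$ with $R<\frac\pi2$. Let $M$ be a filling of~$\partial\Omega$. For $y\in M$ and $\alpha\in S^{n-1}$, put
\begin{equation}\label{eq:fy}
\begin{aligned}
\rho_y(\alpha)&=\min_{a\in\partial M}\big(d_M(y,a)+d(\iota(a),\alpha)\big),\\
f_y(\alpha)&=\tfrac12\big(\rho_y(-\alpha)-\rho_y(\alpha)\big).
\end{aligned}
\end{equation}
The function $f_y(\alpha)$ is odd in~$\alpha$, and is $1$-Lipschitz in each variable. Moreover, $|f_y(\alpha)|\leq\max_a|h_{\iota(a)}(\alpha)|\leq R$. Thus $y\mapsto f_y$ is a $1$-Lipschitz map from~$M$ to~$\HH$. By~\eqref{eq:filling}, we have $f_y=h_{\iota(y)}$ for $y\in\partial M$.

A continuous map $\Phi:M\to S^n_+$ extending~$\iota$ has degree one modulo~$2$ over the interior of~$\Omega$, so its image contains~$\Omega$. If $\Phi$ is Lipschitz, the area formula yields
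\begin{equation}\label{eq:degree}
\vol(\Omega)\leq\int_{\Phi^{-1}(\Omega)}|\Jac\Phi| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{A}]
The upper bound is given by the hemisphere itself. Let $M$ be a filling of the equator. The map $\alpha\mapsto(\alpha\sin R,\cos R)$ does not increase distances, so $M$ is also a filling of~$\partial\Omega_R$ for every $R<\frac\pi2$. Apply~\eqref{eq:degree} to $F(y)=\cen(f_y)$. By Proposition~\ref{prop:main},
\[
\vol(\Omega_R)\leq e^{2.03/3}\vol(M).
\]
Let $R$ tend to~$\frac\pi2$, and note that $2.03/3<\log2$.
\end{proof}

In systolic terms, we obtain the following form of Pu's inequality.

\begin{corollary}
Let $N$ be a closed connected Riemannian $n$-manifold containing a one-sided hypersurface~$P$ isometric to the standard~$\RP^{n-1}$. Suppose that every loop having odd intersection number with~$P$ has length at least~$\pi$. Then
\[
\vol(N)>\tfrac12\vol(\RP^n).
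\]
\end{corollary}

\begin{proof}
Cutting~$N$ along~$P$ produces a connected manifold~$M$ with boundary~$S^{n-1}$, in which $d_M(a,-a)\geq\pi$ for every boundary point~$a$. Hence
\[
d_M(a,b)\geq\pi-d_M(b,-a)\geq\pi-d(b,-a)=d(a,b),
\]
and Theorem~\ref{A} applies.
\end{proof}

\section{When is a cap a minimal filling?}\label{caps}

To remove the factor $e^{2.03\,\delta}$, we push the center toward the pole by an amount depending on~$\delta$. Keep the notation of Proposition~\ref{prop:main}, and write $F(y)=(\bar x,z)$ and $\delta=\delta(f_y)$. Define
\begin{equation}\label{eq:G}
G(y)=(\lambda\bar x,z')\in S^n_+,\qquad\text{where }\lambda=e^{-4\delta/n}.
\end{equation}

\begin{proposition}\label{prop:sharp}
At almost every point where $z'\geq6/\sqrt n$, we have
\[
|\Jac G|\leq e^{-\delta/2}.
\]
\end{proposition}

\begin{proof}
The scaling contributes the factor $\lambda^n=e^{-4\delta}$. We must show that the variation of~$\lambda$ costs little.

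Since $z'^2=1-\lambda^2(1-z^2)$ and $\delta\leq\frac13$, we have $z^2\leq z'^2\leq z^2+\frac8{3n}$. Thus the hypothesis implies
\begin{equation}\label{eq:32}
nz^2\geq32,\qquad\text{and in particular}\quad n\geq32 .
\end{equation}
The horizontal projection $T_xS^n\to\R^n$ has Jacobian~$z$ and sends~$E$ to~$z\bar x$. Differentiating~$\lambda\bar x$, we therefore obtain
\begin{equation}\label{eq:JG}
|\Jac G|=\frac z{z'}\,e^{-4\delta}\,|\det A|,\qquad
A=dF-\frac4{nz}\,E\otimes\operatorname{grad}\delta .
\end{equation}

By Lemma~\ref{lem:var},
\[
\operatorname{grad}\delta=\frac{2(n+1)}z\Big(\int w\varphi\,u-(dF)^*c\Big),
\qquad c=\int\varphi\,q .
\]
As $\int\varphi\,e=0$, we have $c=-\int\varphi Q\,e-\int\varphi\sin\varphi\,\nabla\varphi$, and hence $|c|\leq2D$. Set
\[
\kappa=\frac{8(n+1)}{nz^2},\qquad P=I+\kappa\,E\otimes c,\qquad
\mu=1+\kappa\la E,c\ra .
\]
Then $\det P=\mu$ and $PE=\mu E$. By~\eqref{eq:32}, we have $\kappa\leq(n+1)/4$, so that
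\begin{equation}\label{eq:mu}
|\mu-1|\leq\frac\delta2\leq\frac16,\qquad
\varepsilon:=\frac\kappa{n\mu}\leq\frac{33}{32}\cdot\frac14\cdot\frac65<0.31 .
\end{equation}
Let $b=LE$. Using~\eqref{eq:dF}, we can write
\[
A=P\,dF-\kappa\,E\otimes\int w\varphi\,u
=PL^{-1}\,n\int w\,(e-\varepsilon\varphi\,b)\otimes u .
\]
Now apply~\eqref{eq:amgm}, together with the inequality
\[
|e-\varepsilon\varphi\,b|\leq1-\varepsilon\varphi\la b,e\ra+\tfrac12\varepsilon^2\varphi^2|b|^2 .
\]
Since $w\leq2$ and $nD\leq\delta$, this yields
\begin{equation}\label{eq:detA}
\begin{aligned}
\log|\det A|\leq{}&\log\mu-\log\det L+n\Big|\int p\,\Big|\\
&-\varepsilon\,n\int w\varphi\la b,e\ra+\varepsilon^2|b|^2\,\delta .
\end{aligned}
\end{equation}
By~\eqref{eq:mu} and Lemma~\ref{lem:est}, the first three terms add up to at most $2.53\,\delta$. Also $|b|^2\leq(1+1/\sqrt3)^2<2.5$, so the last term is at most~$0.25\,\delta$.

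It remains to estimate the fourth term. This is where the direction of the push matters. Using $\int\varphi\,e=0$ again, we have
\[
\int w\varphi\la b,e\ra=\la b,SE\ra,\qquad S=\int\varphi\;e\otimes p .
\]
Let $U=\int_0^\varphi t\cos t\,dt$. Then $0\leq U\leq\varphi^2/2$ and $|\nabla U|\leq|\varphi|$. By~\eqref{eq:pqw},
\[
S=\int\varphi\sin\varphi\;e\otimes e+\int e\otimes\nabla U .
\]
Formula~\eqref{eq:parts} shows that $S$ is symmetric and that $S\geq-\frac D2I$. The Cauchy--Schwarz inequality shows that its operator norm is at most $D+\sqrt{D/n}\leq(\delta+\sqrt\delta)/n$. Since $b=(1-\bar Q)E-TE$ and $|T|\leq\sqrt\delta$, we obtain
\[
n\la b,SE\ra\geq-\frac\delta2-\sqrt\delta\,(\delta+\sqrt\delta)\geq-2.08\,\delta .
\]
Hence the fourth term of~\eqref{eq:detA} is at most~$0.65\,\delta$. Altogether $\log|\det A|\leq3.43\,\delta$, and the proposition follows from~\eqref{eq:JG}.
\end{proof}

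\begin{proof}[Proof of Theorem~\ref{B}]
Define $f_y$ by~\eqref{eq:fy} and $G$ by~\eqref{eq:G}. On~$\partial M$ we have $\delta=0$, so $G$ extends~$\iota$. By~\eqref{eq:degree} and Proposition~\ref{prop:sharp},
\[
\vol(\Omega)\leq\int_{G^{-1}(\Omega)}e^{-\delta/2}\leq\vol(M).
\]

Suppose that equality holds. By continuity, $G(M)=\Omega$ and $\delta$ vanishes identically. Thus $f_y=h_{G(y)}$ for every~$y$. Since $x\mapsto h_x$ is an isometric embedding, $G$ is $1$-Lipschitz. As the total volumes agree, $G$ preserves the volume of every Borel set.

The rest of the argument is standard, cf.~\cite{BCG,BI1}. Two disjoint balls of radius~$r$, centered at interior points $y$ and~$y'$, are mapped into a ball of radius $r+d(G(y),G(y'))$. Comparing volumes for small~$r$ shows that $G$ is injective on the interior of~$M$. Taking $r=\frac12d_M(y,y')$ for nearby points shows that it is locally bi-Lipschitz there. Its differential is an isometry almost everywhere, so its inverse is locally $1$-Lipschitz as well. Hence $G$ is a Riemannian isometry between the interiors of $M$ and~$\Omega$, and so between their completions.
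\end{proof}

\begin{remark}\label{rem:layer}
A layer of width $o(1/\sqrt n)$ along the equator contains a vanishing proportion of the volume of~$S^n_+$. On the other hand, the spherical suspension of a filling~$M$ of~$S^{n-1}$ is a filling of~$S^n$ with conical singularities, and it has the same volume ratio to the hemisphere. Inequality~\eqref{eq:degree} is unaffected by such singularities. Consequently, a version of Proposition~\ref{prop:sharp} valid outside a layer of width $o(1/\sqrt n)$ would prove~\eqref{eq:conj} in every dimension, including~$n=2$.
\end{remark}

\section{Filling area of the circle}\label{circle}

For $n=2$, the bound $\delta\leq\frac13$ can be nearly attained only when $\varphi$ is close to a pure third harmonic. For such a harmonic, both $T$ and $\int p$ vanish by symmetry. This allows us to sharpen~\eqref{eq:Jac}.

\begin{proof}[Proof of Theorem~\ref{C}]
Write $e=(\cos\theta,\sin\theta)$, and let $\|\cdot\|$ be the $L^2$-norm for the probability measure on the circle. Let $\varphi$ be a function of~$\HH$ seen from its center. Decompose it as $\varphi=\psi+\chi$, where $\psi$ is its third harmonic, and put $a=\|\psi\|$ and $s=\|\chi\|$. Since $\chi$ involves only frequencies at least~$5$,
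\begin{equation}\label{eq:ellipse}
9a^2+25s^2\leq1,\qquad
\bar Q\leq\frac{a^2+s^2}2\leq\frac1{18}-\frac89s^2 .
\end{equation}

By~\eqref{eq:L}, we have $\det L=(1-\bar Q)^2-9m^2$, where $m$ is the maximum over~$\theta_0$ of $\int Q\cos(2\theta-\theta_0)$. The function $\cos\psi$ has period~$2\pi/3$, so it is orthogonal to $\cos(2\theta-\theta_0)$. Furthermore, $|\cos\varphi-\cos\psi|\leq\frac12|\chi|\,|2\psi+\chi|$ and $\|\psi\cos(2\theta-\theta_0)\|=a/\sqrt2$. Hence
\[
m\leq\frac s2\,(\sqrt2\,a+s)\leq\frac s2\sqrt{\frac29+\frac1{25}},
\]
that is, $9m^2\leq0.59\,s^2$. Together with~\eqref{eq:ellipse}, this gives
\begin{equation}\label{eq:det2}
\det L\geq\Big(\frac{17}{18}\Big)^2+1.089\,s^2 .
\end{equation}

Next, we have $\varphi(\pi)=-\varphi(0)$ and $\int_0^\pi\varphi'\sin\theta\,d\theta=0$. Therefore
\[
2|\varphi(0)|\leq\int_0^\pi\Big|1-\frac2{\sqrt3}\sin\theta\Big|\,d\theta=\frac\pi3 .
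\]
The origin of~$\theta$ is arbitrary, so $|\varphi|\leq\pi/6$ and $\|\varphi^2\|\leq\pi/18$. The function $g(t)=t-\sin t$ satisfies
\[
|g(\varphi)-g(\psi)|\leq\tfrac16|\varphi^3-\psi^3|\leq\tfrac14|\chi|\,(\varphi^2+\psi^2),
\]
and $g(\psi)$ is orthogonal to the linear functions. Moreover, we have $\|\psi^2\cos(\theta-\theta_0)\|=\frac{\sqrt3}2a^2\leq\frac{\sqrt3}{18}$. By~\eqref{eq:pbar},
\begin{equation}\label{eq:p2}
\Big|\int p\,\Big|=2\,\Big|\int\big(g(\varphi)-g(\psi)\big)e\,\Big|
\leq\frac{\pi+\sqrt3}{36}\,s\leq0.136\,s .
\end{equation}

Insert \eqref{eq:det2} and~\eqref{eq:p2} in the first inequality of~\eqref{eq:Jac}. By the Cauchy--Schwarz inequality,
\[
|\Jac F|\leq\frac{(1+0.136\,s)^2}{(17/18)^2+1.089\,s^2}
\leq\Big(\frac{18}{17}\Big)^2+\frac{0.136^2}{1.089}<1.1381 .
\]
As in the proof of Theorem~\ref{A}, we conclude that $\area(M)\geq2\pi/1.1381>5.52$.
\end{proof}

\begin{question}
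The map $\cen$ commutes with the Lorentz group, whereas the correction~\eqref{eq:G} singles out the pole. Is there a correction of~$\cen$ whose Jacobian is at most~$1$ over the whole hemisphere? By~\eqref{eq:degree}, it would establish~\eqref{eq:conj}.
\end{question}

\end{document}
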